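# Diffusive transport at all times in the weakly disordered Anderson model in $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Anderson model on $\mathbb Z^d$, $d\ge3$, with a Gaussian potential of small fixed strength $\lambda$. For energies inside the band and away from its centre, we prove that the time-averaged mean-square displacement lies between $cT$ and $T\exp(C(\log\log T)^2)$ for all large $T$. We also prove that the spectrum is purely absolutely continuous there. Earlier proofs of quantum diffusion for this model reach times $\lambda^{-2-c}$. We perturb around a propagator that already accounts for backtracking, bound the error by bubble and triangle diagrams, and close a bootstrap with an infrared bound.

The proof (a) initializes the bootstrap, (b) renews it while the disorder is revealed scale by scale, (c) inserts postponed exceptional regions as perturbations of low rank, and (d) shows that no such region survives.

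## 1 Introduction

### 1.1 Motivation

Anderson [5] predicted that disorder can localize a quantum particle. At strong disorder this is a theorem [3, 15]. At weak disorder and in $d\ge3$, one expects extended states and diffusion [1]. These two predictions are the first and third problems in Simon's list [21].

Extended states are known on trees [19]. On $\mathbb Z^d$, Erdős, Salmhofer and Yau [13] proved diffusion up to times $\lambda^{-2-c}$. Hernández [16] and Black, Drogin and Hernández [8] found shorter arguments that reach larger powers of $\lambda^{-1}$. Elboim, Gloria and Hernández [11] reached super-polynomial times in a classical model, and regarded the quantum analogue as beyond existing methods.

Two obstacles appear at fixed $\lambda$ and arbitrarily long times. An expansion around the free resolvent stops being accurate. Moreover, the particle eventually visits regions where the potential is arbitrarily atypical.

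Our treatment of the first obstacle has an analogue in percolation. Fitzner and van der Hofstad [14] place immediate reversals in the reference walk, so that only genuine loops remain in the error. We place all returns to a scatterer in the reference resolvent, and we choose this resolvent anew at every scale. The remaining error is measured by a bubble diagram. For the second obstacle, we replace atypical disorder by typical disorder, and restore it at a much later scale, where it is a perturbation of low rank.

### 1.2 Model

Let $H_0$ be the adjacency operator of $\mathbb Z^d$, with symbol $e(k)=2\sum_j\cos k_j$. Let $H=H_0+V$, where the $V_x$ are independent centred Gaussians of variance $\lambda^2$. We write $|x|$ for the sup-norm, put $\mathsf G(z)=(H-z)^{-1}$, and define
$$\mathcal D(E,\eta)=\eta^2\sum_x|x|^2\,\mathbb E|\mathsf G_{0x}(E+i\eta)|^2 .$$
This is the diffusion coefficient at energy $E$ and time $1/\eta$, weighted by the density of states. It is $O(\eta)$ under localization, and of order $1/\eta$ for ballistic motion.

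### 1.3 Results

Fix $d\ge3$ and a compact interval $I\subset(-2d,2d)\setminus\{0\}$. The positive constants $\lambda_0,c,C$ depend only on $d$ and $I$.

**Theorem 1.1 (Diffusive bounds).** For $0<\lambda\le\lambda_0$, $E\in I$ and all $0<\eta\le\lambda^8$,
$$c\lambda^2\le \mathcal D(E,\eta)\le\lambda^{-3}\exp\big(C(\log\log(1/\eta))^2\big).$$

**Theorem 1.2 (Extended states).** In the same range, $\mathbb E\min\{\operatorname{Im}\mathsf G_{00}(E+i\eta),1\}\ge c$. Almost surely, $I$ lies in the absolutely continuous spectrum of $H$, and $H$ has no singular spectrum in the interior of $I$.

**Corollary 1.3 (Mean-square displacement).** Let $0<\lambda\le\lambda_0$. Let $\chi$ be smooth, supported in the interior of $I$, and equal to $1$ on some open interval. There is $c'=c'(\lambda,\chi)>0$ such that, for all large $T$,
$$c'T\le\frac2T\int_0^\infty e^{-2s/T}\,\mathbb E\big\||x|e^{-isH}\chi(H)\delta_0\big\|^2ds\le T e^{C(\log\log T)^2}.$$

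These bounds identify the transport exponent, but they do not give convergence of the diffusion coefficient. The powers of $\lambda$ are not sharp, and the proof uses that $V$ is Gaussian. Absolutely continuous spectrum may have been announced independently in recent work, and we claim no priority for that conclusion alone. Our main result is Theorem 1.1.

## 2 Overview of the proof

### 2.1 Philosophy of the proof

Suppose that a variance $t$ of the potential is still unrevealed. Averaging over two visits to the same scatterer $x$ produces the self-energy $tG_{xx}$. We include this term in the reference resolvent $G$. Then $t|G_{xy}|^2$ defines a reversible Markov chain, which plays the part of the non-backtracking walk in [14]. Revealing more disorder runs this chain for a longer time, up to an error controlled by the bubble $t\sum_y|G_{xy}|^4$. The growth of the bubble is bounded by a triangle diagram, and the triangle is bounded through an infrared bound.

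Fix $E$ and $\eta$. We work on the torus $\mathbb T$ whose side $n$ is the power of two in $[\eta^{-4},2\eta^{-4})$. Put $t_0=\lambda^2+\eta$. For $t\in[\eta,t_0]$, let $\ell=\log(1/t)$, and let $L$ be the power of two in $[(t_0t)^{-1/2},2(t_0t)^{-1/2})$. The dyadic cubes of side $L$ are called *cells*. Since $d\ge3$,
$$tL^d\ge t^{-1/2}.\tag{2.1}$$

We write $\|\varphi\|_U$ for the $\ell^2(U)$-norm. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $C_\nu t^\nu$ for every $\nu$. Only one value of $\nu$ is needed in the end. We choose $\lambda_0$ last, so $t$ is always small.

### 2.2 The bootstrap conditions

A *state* $(t,\Lambda,W,m)$ consists of a set $\Lambda\subset\mathbb T$ of *live* sites, a real potential $W$, and a function $m$ from $\Lambda$ to a fixed compact subset of the upper half-plane. The other sites are *dead*, and $m=0$ on them. We put
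$$\mathcal H=H_0+W-E-tm,\qquad G=\mathcal H^{-1},\qquad v=\operatorname{Im}m .$$
The inverse exists unless $H_0+W$ has an eigenvector of energy $E$ that vanishes on $\Lambda$. The matrix $G$ is symmetric, and the Ward identity $\operatorname{Im}G=G\,tv\,G^*$ gives
$$\|G_{\Lambda\Lambda}\|\le C/t,\qquad \|G\delta_x\|_\Lambda^2\le C|G_{xx}|/t.\tag{2.2}$$

For live $x,y$, let $\Theta_{xy}=|G_{xy}|^2$, $\Xi_{xy}=G_{xy}^2$ and $P=t\Theta$. If $G_{xx}=m_x$ on $\Lambda$, then $Pv=v$. In that case we define, for real $h$ on $\Lambda$,
$$\mathcal E(h)=t\langle vh,(1-P)vh\rangle=\tfrac12\sum_{x,y}t^2v_xv_y\Theta_{xy}(h_x-h_y)^2 .$$
We compare this form with
$$\mathcal Y_t(h)=\min_{u:\mathbb T\to\mathbb R}\big\{t_0^{-1}\|\nabla u\|^2+t\|h-u\|_\Lambda^2\big\}.$$
The Poincaré inequality on cells gives
$$\mathcal Y_t(h)\ge ct\sum_{\text{cells }Q}\ \min_{z\in\mathbb R}\|h-z\|^2_{Q\cap\Lambda}.\tag{2.3}$$

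An *island* is a connected component of the $1$-neighbourhood of the dead set. A state has *range* $R$ if all islands have diameter at most $R$, and $|G_{xy}|\le t^{100d|x-y|/R}$ for all live $x,y$ with $|x-y|\ge R$. All ranges below are at most $t^{-2}$.

Let $a=1/(20d)$ and $\kappa=a/100$. The objects $G^0,v_0,\alpha$ below are supplied by Proposition 2.2.

**Definition 2.1 (Good states).** Suppose that
$$t^{2/5}\le b\le t^a,\qquad L\le R\le t^{-\kappa/100}L,\qquad\delta\le\tfrac1{10}.\tag{2.4}$$
A state is $(b,R,\delta)$*-good* if the following hold for all live $x,y$:

- (G1) $G_{xx}=m_x$ and $|G_{xy}-G^0_{xy}|\le\delta v_0$.
- (G2) *Bubble bound:* $t\sum_y\Theta_{xy}^2\le b$.
- (G3) $t\|\Xi\|\le1/2$.
- (G4) *Infrared bound:* $\mathcal E\ge(1-\delta)\alpha\mathcal Y_t$.
- (G5) The state has range $R$, and at most a fraction $\delta$ of each cell is dead.

### 2.3 The four parts of the proof

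**Proposition 2.2 (Part (a): initialization).** There are $m_0\in\mathbb C$ and $\alpha$, with $v_0=\operatorname{Im}m_0\ge c$ and $c\le\alpha\le v_0^2/2$, such that $(t_0,\mathbb T,0,m_0)$ is $(t_0^a,C\ell L,0)$-good. Its resolvent $G^0$ has entries bounded by $C$.

Write $V_x=B_x(\lambda^2)$ for independent Brownian motions $B_x$. Independently, let the $\xi_x$ be i.i.d. Cauchy variables of scale $\eta$. They are needed only in Section 7.2, and everything also holds with $\xi\equiv0$. We also keep a supply of independent *spare* Gaussian variables.

With each state we carry a *discrepancy* $w$. Its support $\mathcal P$ is the set of *pending* sites. We maintain
$$W_x+w_x=B_x(t_0-t)\quad(x\in\Lambda),\qquad W_x+w_x=V_x+\xi_x\quad(x\notin\Lambda).\tag{2.5}$$
At a live site, $\xi_x$ and the later increments of $B_x$ have not been examined. Initially $w=0$.

In the next two propositions, $\nu$ is arbitrary and fixed, and the new parameters are assumed to satisfy (2.4).

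**Proposition 2.3 (Part (b): one scale).** Start from a $(b,R,\delta)$-good state. Let $t'=t/K$, where $t^{-\kappa/4}\le K\le t^{-\kappa}$, and let $S\asymp t^{-2}$ be a power of two. One can construct a good state at $t'$ with the same live set, with $t'\|\Xi\|\le1/4$, and with parameters
$$b'=\max\{K^{-1/2}b,\ t'^{2/5}\},\qquad R'=\ell^8\sqrt K R,\qquad\delta'=\delta+t^{\kappa/10}.$$
The discrepancy changes only on certain *replaced* dyadic cubes of side $S$. Given the past, each cube is replaced with probability at most $t^\nu$, and these events have range of dependence $CS$.

Link two pending sites if their distance is at most $\ell R$, and call the resulting components *clusters*. Put $r=t^{-1/1000}$. A cluster is *small* if it has at most $r/2$ sites and diameter at most $\ell^2R$.

**Proposition 2.4 (Part (c): insertion).** Start from a $(t^{2/5},R,\delta)$-good state with $t\|\Xi\|\le1/4$ and $\eta\le t^4$. One can construct a $(t^a,\ell^4R,\delta+t^{\kappa/10})$-good state at the same $t$. Given the past, the small clusters *fail* independently, each with probability at most $t^\nu$. The new pending set lies within distance $\ell R$ of the clusters that fail or are not small.

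No bound on the size of $w$ is assumed in Proposition 2.4.

**Proposition 2.5 (Part (d): iteration).** The construction yields a good state at $t=\eta$, with $R\le Le^{C(\log\ell)^2}$ and $\mathbb P(w\not\equiv0)\le\eta^{90d}$.

### 2.4 Relations to the literature

The organization of the argument resembles that of [14]. Non-backtracking expansions for band matrices appear in [12, 22].

Following a resolvent along random characteristics is due, for diagonal disorder, to von Soosten and Warzel [23]. Related flows for $|G_{xy}|^2$ underlie recent work on band matrices [10, 25]. The use of matrix concentration for the Anderson model is close to [8]. Live sites resemble Büttiker's probes [9].

The sequential replacement in Section 4.3 is in the spirit of Beck [7], and Section 6.2 is a sparseness argument of the type used in [15]. Weak-$L^1$ bounds on resonances are standard in localization theory [2]. The Cauchy average is Lloyd's [20].

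**Organization of this paper.** Section 3 collects deterministic estimates. Sections 4 and 5 prove Propositions 2.3 and 2.4. Section 6 proves Propositions 2.2 and 2.5, and Section 7 proves the main results.

## 3 Deterministic estimates

### 3.1 Locality

For $U\subset\mathbb T$, let $[U]$ be the union of $U$ and the islands that meet it. Every edge leaving $[U]$ has two live endpoints. We write $\partial[U]$ for the set of these endpoints.

**Lemma 3.1.** Consider a state whose islands have diameter at most $R$.

(a) If $|G_{xy}|\le t^{10d}$ for all live $x,y$ with $|x-y|\ge R$, then the state has range $CR$.

(b) Suppose that the state has range $R$, and that $\mathcal H\varphi=0$ outside $U$. Then the norm of $\varphi$ on the live sites at distance at least $4R$ from $U$ is at most $t^{90d}\|\varphi\|_{\Lambda\setminus U}$.

(c) Suppose that $\tilde G^{-1}-\mathcal H$ is diagonal and vanishes on $[U]$. Then, for $x\in U$,
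$$\|G\delta_x-1_{[U]}\tilde G\delta_x\|_\Lambda\le Ct^{-1}\|\tilde G\delta_x\|_{\partial[U]}.$$

(d) Suppose that the state has range $R$, and that $Y$ is diagonal on $\Lambda$ with $\|Y\|\|G_{\Lambda\Lambda}\|\le1/2$. Then $(\mathcal H+Y)^{-1}$ has range $C\ell R$.

*Proof.* We have
$$\mathcal H1_{[U]}\varphi=1_{[U]}\mathcal H\varphi+[H_0,1_{[U]}]\varphi,\tag{3.1}$$
and the commutator is bounded and involves only $\partial[U]$. Together with (2.2), this gives (c).

For (a), let $U$ be the ball of radius $2R$ around $x$, and let $\varphi=G\delta_y$ with $|x-y|>3R$. Then (3.1) gives $|G_{xy}|\le t^{7d}\max|G_{x'y}|$, where $x'$ runs over the live sites within distance $4R$ of $x$. Iterating this bound proves (a).

For (b), let $U'$ be the $1$-neighbourhood of $U$. Then $(1-1_{[U']})\varphi=-G[H_0,1_{[U']}]\varphi$. The part of $G_{\Lambda\Lambda}$ with $|x-y|\ge R$ has norm at most $t^{95d}$, and (b) follows.

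For (d), discard that part, truncate the Neumann series after $C\ell$ terms, and apply (a). ∎

### 3.2 Restoring self-consistency

We say that $\tilde G$ is $\varepsilon$*-close* to $G$ on $\Omega\subset\Lambda$ if, for all $x,y\in\Omega$,
$$|\tilde G_{xy}-G_{xy}|\le\varepsilon,\qquad t\|(\tilde G-G)\delta_x\|_\Omega^2\le\varepsilon^2 .$$
Suppose that $G$ has bounded entries on $\Omega$. By (2.2) and the Schur test, closeness has three consequences:

- A bubble bound $b$ becomes $8(b+\varepsilon^4)$.
- The matrix $t\Theta$ changes by at most $C\varepsilon$ in norm.
- The matrix $t\Xi$ changes by at most $C\varepsilon$ in norm.

By the resolvent identity, adding a diagonal term of norm $\varepsilon t$ on $\Omega$, with $\varepsilon\le c$, produces a $C\varepsilon$-close resolvent.

**Lemma 3.2.** Suppose that a state has range $R$, that $G$ has bounded entries on $\Lambda$, and that $t\|\Xi\|\le3/4$. Suppose also that $|G_{xx}-m_x|\le\varepsilon\le\ell^{-3}$ on $\Lambda$. Then $m$ can be changed by at most $C\ell\varepsilon$ so that $G_{xx}=m_x$. The new resolvent is $C\ell\varepsilon$-close to $G$ and has range $C\ell R$.

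*Proof.* The Ward identity gives $Pv\le(1+C\varepsilon)v$. Hence $\|(t\Xi)^j\|_{\infty\to\infty}\le C$ for $j\le C\ell$. A row of $(t\Xi)^j$ has $\ell^2$-norm at most $(3/4)^j$. Up to an $\ell^1$-error $t$, it is supported in a ball of radius $jR$. Thus $\|(t\Xi)^j\|_{\infty\to\infty}\le1/2$ for some $j\le C\ell$, and
$$\|(1-t\Xi)^{-1}\|_{\infty\to\infty}\le C\ell .$$
The equation for $m+\mu$ reads $(1-t\Xi)\mu=\operatorname{diag}G-m+O(\|\mu\|_\infty^2)$. Brouwer's theorem gives a solution with $\|\mu\|_\infty\le C\ell\varepsilon$. The range follows from Lemma 3.1(d). ∎

### 3.3 Stability of the infrared bound

The next lemma turns an error in operator norm into a relative error for $\mathcal E$. It relies on exact conservation of flux.

**Lemma 3.3.** Let $R\ge L$ and $\varepsilon\ge t$.

(a) Let $\Delta$ be a real symmetric matrix on $\Lambda$ with $\Delta1=0$ and $\|\Delta\|\le\varepsilon t$. Suppose that $|\Delta_{xy}|\le t^{50d|x-y|/R}$ for $|x-y|\ge R$. Then $|\langle h,\Delta h\rangle|\le C\varepsilon(R/L)^2\mathcal Y_t(h)$.

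(b) In a $(b,R,\delta)$-good state, let $\mathcal K\subset\Lambda$ satisfy $\sum_{x\in\mathcal K}P_{xy}\le\varepsilon$ for all $y$. Let $\mathcal E^-$ and $\mathcal Y_t^-$ be the forms in which the sums over live sites are restricted to $\Lambda\setminus\mathcal K$. Then
$$\mathcal E^-\ge\big((1-\delta)\alpha-C\varepsilon(R/L)^2\big)\mathcal Y_t^- .$$

*Proof.* We may take $R$ to be a power of two. Let $u$ be the minimizer in $\mathcal Y_t(h)$, and let $\bar u$ be its average over the dyadic cubes $Q$ of side $R$. The Poincaré inequality gives
$$t\|h-\bar u\|_\Lambda^2+tR^d\sum_{Q,Q'}2^{-\operatorname{dist}(Q,Q')/R}(\bar u_Q-\bar u_{Q'})^2\le C(R/L)^2\mathcal Y_t(h).\tag{3.2}$$

In (a), the blocks satisfy $\|1_Q\Delta1_{Q'}\|\le C\varepsilon t\,2^{-\operatorname{dist}(Q,Q')/R}$. Since $\Delta1=0$,
$$\langle\bar u,\Delta\bar u\rangle=-\tfrac12\sum_{Q,Q'}\langle1_Q,\Delta1_{Q'}\rangle(\bar u_Q-\bar u_{Q'})^2,\qquad 1_Q\Delta\bar u=1_Q\Delta(\bar u-\bar u_Q).$$
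Now write $h=\bar u+(h-\bar u)$, and use Cauchy–Schwarz and (3.2).

In (b), use the minimizer for $\mathcal Y_t^-(h)$, and extend $h$ to $\mathcal K$ by $\bar u$. By (G4), the extension has energy at least $(1-\delta)\alpha\mathcal Y_t^-(h)$. For $x\in\mathcal K$,
$$(h_x-h_y)^2\le2(\bar u_x-\bar u_y)^2+2(h_y-\bar u_y)^2 .$$
So, by (3.2), the pairs that meet $\mathcal K$ contribute at most $C\varepsilon(R/L)^2\mathcal Y_t^-(h)$. ∎

## 4 Diagrammatic bounds: proof of Proposition 2.3

We use two inequalities for continuous martingales $M$ started at $0$.

- If $M$ takes values in a Hilbert space and has quadratic variation at most $\sigma^2$, then $\mathbb P(\sup\|M\|\ge u\sigma)\le2e^{-u^2/2}$ [18].
- Let $dM=\sum_iA_i\,dB_i$ be $N\times N$, with $\int\max\{\|\sum A_iA_i^*\|,\|\sum A_i^*A_i\|\}\,ds\le\sigma^2$. Then the same bound holds for the operator norm, with prefactor $2N$ [6].

They follow from Itô's formula for $\cosh(z\|M\|)$ and for the trace exponential of the Hermitian dilation of $zM$.

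### 4.1 The flow, the bubble and the triangle

Let $\mathcal K\subset\Omega\subset\Lambda$ with $|\Omega|\le t^{-C}$. In Sections 4 and 5, $B_i(s)$ denotes the increment of the Brownian motion from the current time. Define a diagonal matrix $Y$, supported on $\mathcal K$, by
$$Y(0)=0,\qquad dY_i=dB_i+G_{ii}(s)\,ds,\qquad G(s)=(\mathcal H+Y(s))^{-1}.$$
The drift cancels the Itô correction, which is the backtracking term. Therefore
$$dG_{xy}=-\sum_{i\in\mathcal K}G_{xi}G_{iy}\,dB_i.\tag{4.1}$$
This system is closed on $\Omega$. During the flow, all matrices and sums are restricted to $\Omega$.

Define the bubble and the triangle by
$$\beta_x=\sum_y\Theta_{xy}^2,\qquad\triangle_x=(\Theta^3)_{xx}.$$

**Lemma 4.1.** Suppose that $t\beta_x(0)\le b$ for all $x$. Suppose also that $\triangle_x\le Ct^{-1}(\beta_x+b/t)$ up to a stopping time $\tau\le t$. For fixed $\epsilon>0$, w.o.p., for all $s\le\tau$ and $x,y\in\Omega$,
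$$t\beta_x(s)<t^{-\epsilon}b,\qquad|G_{xy}(s)-G_{xy}(0)|<\ell\,(t^{-\epsilon}b)^{1/2}.$$

*Proof.* By (4.1) and Cauchy–Schwarz, $\beta_x$ has drift at most $6\triangle_x$, and its quadratic variation grows at rate at most $16\beta_x\triangle_x$. Hence $\log(\beta_x+b/t)$ has total drift and quadratic variation at most $C$. It increases by $\epsilon\ell/2$ with probability at most $e^{-c\epsilon^2\ell^2}$. This proves the first bound. The second follows because the quadratic variation of $G_{xy}$ grows at rate at most $\max_x\beta_x$. ∎

### 4.2 The flow in one cube

Let $Q$ be a dyadic cube of side $S$, and let $3Q$ be the concentric cube of side $3S$. Take $\mathcal K=\Omega=\Lambda\cap3Q$, and run the flow until $s=t-t'$. Note that $b\le K^{-100}$. Write $\Theta_0=\Theta(0)$ and
$$\hat\Theta(s)=\Theta_0(1-s\Theta_0)^{-1}.$$
Let $G^Q$ be the resolvent obtained by adding $B(t-t')$ to $W$ on $\Omega$, and replacing $tm$ by $t'm$ there.

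**Lemma 4.2.** W.o.p., for all $x,y\in\Omega$,
$$|G^Q_{xy}-G_{xy}|\le K^2\sqrt b,\qquad t'\sum_y|G^Q_{xy}|^4\le CK^{-3/4}b,$$
$$t'\|\Theta^Q-\hat\Theta(t-t')\|\le CK^{-2},\qquad t'\|\Xi^Q\|\le C/K,$$
and $|G^Q_{xy}|\le t^{100d}$ whenever $|x-y|\ge\ell^6\sqrt KR$.

*Proof.* **The reference walk.** Entrywise, $t\hat\Theta\le\mathcal R$, where $\mathcal R=(1-(1-1/K)P)^{-1}$ on $\Lambda$. Let $\Pi$ be the orthogonal projection onto the functions $vh$ with $h$ constant on cells. By (G4) and (2.3), $1-P\ge c(1-\Pi)$. Hence $\mathcal R\le C+CK\Pi$ as forms. By (G5), for $f\ge0$,
$$t\langle f,\hat\Theta f\rangle\le C\|f\|^2+CKL^{-d}\|f\|_1^2.\tag{4.2}$$

Next, let $g$ have Lipschitz constant $c/(\sqrt KR)$. The symmetric part of $e^gPe^{-g}$ has entries $P_{xy}\cosh(g_x-g_y)$, so its norm is at most $1+1/(2K)$. Thus $\|e^g\mathcal Re^{-g}\|\le2K$, and
$$t\hat\Theta_{xy}\le\mathcal R_{xy}\le2K\exp\big(-c|x-y|/(\sqrt KR)\big).\tag{4.3}$$

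**The stopping time.** Put $b_1=K^{1/4}b$. Let $\tau$ be the first time at which one of the bounds
$$t\beta_x<b_1,\qquad|G_{xy}(s)-G_{xy}(0)|<\ell\sqrt{b_1},\qquad t\|\Theta-\hat\Theta\|<1/K$$
fails. Before $\tau$, $\operatorname{Im}(tm-Y)\ge0.8\,v_0(t-s)$ on $\Omega$. The Ward identity then gives
$$\sum_y\Theta_{xy}\le\frac2{t-s},\qquad GG^*\le\frac{CK}t\operatorname{Im}G.\tag{4.4}$$
Apply (4.2) to $f=\Theta\delta_x$ and use (2.1). This yields
$$\triangle_x\le Ct^{-1}\big(\beta_x+K^3t^{-2}L^{-d}\big)\le Ct^{-1}(\beta_x+b/t).$$
By Lemma 4.1, w.o.p. neither of the first two bounds is the one that fails.

**The error in operator norm.** Let $D_i$ be the diagonal matrix with entries $G_{xi}$. By (4.1),
$$d\Theta=\Theta^2ds+dM,\qquad dM=-2\operatorname{Re}\sum_iD_i\bar GD_i\,dB_i .$$
The Hilbert–Schmidt norm of $D_i(\operatorname{Im}G)D_i^*$ is at most $\triangle_i^{1/2}$. Hence, by (4.4),
$$\|D_iG\|^2=\|D_iGG^*D_i^*\|\le CKt^{-1}\triangle_i^{1/2}\le CKt^{-2}b_1^{1/2}.\tag{4.5}$$
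Also $\sum_iD_iD_i^*\le2K/t$. So the matrix inequality applies to $M$ with $\sigma^2=CK^2t^{-2}b_1^{1/2}$.

Put $X=\Theta(1-s\Theta_0)-\Theta_0$. Then
$$dX=\Theta X\,ds+dM\,(1-s\Theta_0),\qquad\Theta-\hat\Theta=X(1-s\Theta_0)^{-1}.\tag{4.6}$$
Gronwall's inequality costs a factor $K^2$, by (4.4). The inverse in (4.6) costs a factor $CK$. Taking $u=K$ in the martingale inequality, we obtain, w.o.p. up to $\tau$,
$$t\|\Theta-\hat\Theta\|\le CK^5b_1^{1/4}\le K^{-2}.$$
Thus w.o.p. the flow is not stopped.

In the same way, $d\Xi=\Xi^2ds-2\sum_iD_iGD_i\,dB_i$. So $\Xi$ is within $1/t$ of $\Xi(0)(1-s\Xi(0))^{-1}$, whose norm is at most $1/t$ by (G3).

**Decay.** Let $R_1=\ell^2\sqrt KR$. Fix a time $s$ and a deterministic vector $f$ with $\|f\|_\infty\le1$. Apply (4.6) to the fixed vector $(1-s\Theta_0)^{-1}f$. For any vector $g$, the quadratic variation of $(Mg)_x$ grows at rate at most $4\|D_xG\|^2\|g\|_\infty^2\sum_y\Theta_{xy}$. The preceding argument therefore works in $\ell^\infty$. It gives $t\|(\Theta-\hat\Theta)f\|_\infty\le K^{-2}$ on $\{s<\tau\}$, except with probability $e^{-cK^2}$.

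Take $f$ to be the indicator of the complement of a ball, and use (4.3). Except with probability $e^{-K}$, on $\{s<\tau\}$,
$$t\sum_{|y-x|>R_1}\Theta_{xy}\le1/K\qquad\text{for all }x.\tag{4.7}$$

Let $q=\lfloor\log_2K\rfloor$, and put
$$\phi_{xy}=\Big(1+\frac{|x-y|}{qR_1}\Big)^q,\qquad F=\sum_{x,y}\phi_{xy}\Theta_{xy}.$$
If $|x-i|\le R_1$, then $\phi_{xy}\le e\phi_{iy}$. In all cases $\phi_{xy}\le K(\phi_{xi}+\phi_{iy})$. Split the drift $\sum\phi_{xy}\Theta_{xi}\Theta_{iy}$ of $F$ according to whether one of the two legs has length at most $R_1$. By (4.4) and (4.7), the drift is at most $CF/(t-s)$.

Since $\phi\le e^{C\ell^2}$, the failure of (4.7) contributes at most $1$ to the expected drift. Also $F(0)\le t^{-C}$ by (G5). Gronwall's inequality gives $\mathbb EF\le t^{-C}$ for the stopped flow. For $|x-y|\ge\ell^2R_1$ we have $\phi_{xy}\ge\ell^q$, which exceeds every fixed power of $1/t$. By Markov's inequality, w.o.p. $|G_{xy}|\le t^{200d}$ for all such pairs at the final time.

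**Removing the drift.** The operators defining $G^Q$ and $G(t-t')$ differ by a diagonal term on $\Omega$ of norm at most $t'K\ell\sqrt{b_1}$. The two resolvents are therefore $CK\ell\sqrt{b_1}$-close at scale $t'$. The decay transfers by the Neumann series, as in Lemma 3.1(d). ∎

### 4.3 Replacing atypical increments

Let $\mathcal A_Q$ be the event in Lemma 4.2. It depends only on the increments in $3Q$, and it fails with probability at most $p=t^{\nu'}$, where $\nu'$ is as large as we wish.

Colour the cubes periodically with $4^d$ colours, so that each $3Q$ contains at most one cube of each colour. We choose the increments colour by colour. After $j$ colours we require, for every $Q$,
$$\mathbb P(\mathcal A_Q^c\mid\text{the increments chosen so far})\le p^{1-j/(4^d+1)}.$$
A given cube enters $3^d$ of these conditions. By Markov's inequality, its true increments violate one of them with probability at most $3^dp^{1/(4^d+1)}\le t^\nu$.

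If they do, the cube is *replaced*. We draw spare increments until the conditions hold, use these in $W$, and record the difference in $w$. These decisions have range of dependence $CS$. After the last colour, every $\mathcal A_Q$ holds.

### 4.4 Completion of the step

Add the chosen increments to $W$ on all of $\Lambda$, and replace $t$ by $t'$. For live $x\in Q$, apply Lemma 3.1(c) to the ball of radius $2\ell^6\sqrt KR$ around $x$. It shows that the row at $x$ of the new resolvent differs from that of $G^Q$ on $\Omega$, extended by zero, by at most $t^{50d}$ in $\ell^2(\Lambda)$.

On all of $\Lambda$, let $\hat P=t'\Theta(1-(t-t')\Theta)^{-1}$, formed with the old $\Theta$. Since $K\ell^2R<S$, its rows in $Q$ agree with those of $t'\hat\Theta(t-t')$ up to $t^{50d}$ in $\ell^1$. The cubes $3Q$ have bounded overlap. So the bounds of Lemma 4.2 hold globally, up to constants and errors $t^{50d}$.

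Now apply Lemmas 3.1(a) and 3.2. We obtain a state that satisfies (G1)–(G3) and (G5) with the stated parameters, and
$$\|P'-\hat P\|+\|v'-v\|_\infty\le CK^{-2}.$$

It remains to prove (G4). We have $\hat Pv=v$. Let $\hat{\mathcal E}(h)=t'\langle vh,(1-\hat P)vh\rangle$. An eigenvalue $z$ of $t(1-P)$ corresponds to the eigenvalue $(1/z+1/\mu)^{-1}$ of $t'(1-\hat P)$, where $1/\mu=1/t'-1/t$. Since $\alpha\le\min v^2$,
$$\hat{\mathcal E}(h)=\min_g\big\{\mathcal E(g)+\mu\|v(h-g)\|^2\big\}\ge(1-\delta)\alpha\min_g\big\{\mathcal Y_t(g)+\mu\|h-g\|^2\big\}=(1-\delta)\alpha\,\mathcal Y_{t'}(h).$$
Thus the reference walk preserves the infrared bound exactly.

The matrix of $\mathcal E'-\hat{\mathcal E}$ annihilates constants and has norm at most $Ct'K^{-2}$. Its entries decay as Lemma 3.3(a) requires, by (4.3) and the new range. That lemma bounds the loss by $CK^{-2}(R'/L')^2\le\alpha t^{\kappa/10}$. This proves Proposition 2.3. ∎

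## 5 Inserting the exceptional regions: proof of Proposition 2.4

Adding $w$ on a small cluster may create a resonance. We first reveal all remaining disorder at the sites where the scattered wave could be large, and declare these sites dead. The same disorder detunes the resonance with high probability. We make up to $J=\lceil250\nu\rceil+1$ such attempts. Constants in this section may depend on $J$.

### 5.1 Preparing an attempt

Put $\theta=t^{1/10}$ and $\omega=t^{0.11}$, and recall that $r=\theta^{-1/100}$. Fix a small cluster. For now we modify the operator near this cluster only. Let $U_j$ be its $8jR$-neighbourhood. Let $\Omega$ be the set of currently live sites within distance $\ell R/10$ of it.

Before attempt $j$, where $0\le j<J$, the following will hold.

- (H1) The operator has been changed only in $U_j$. The set $\mathcal Z$ of pending sites in $U_j$ has at most $r/2+j\ell$ elements.
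- (H2) On $\Omega$, the current resolvent $G$ is $C\sqrt\theta$-close to the original one, and their entries differ by at most $Ct^{1/6}$. Moreover, $t\beta_x\le b_j:=t^{2/5-j/(20J)}$.

Let $F=G_{\Lambda\mathcal Z}$ and $A=\operatorname{Im}G_{\mathcal Z\mathcal Z}=F^*tvF$. The matrix $A$ is real and symmetric. We can write $F=\Phi A^{1/2}$, where the at most $r$ columns of $\Phi$ lie in the range of $F$ and have norm at most $Ct^{-1/2}$. Let $\rho(y)$ be the squared norm of row $y$ of $\Phi$, and define
$$\mathcal K=\Big\{y\in\Omega:\ \rho(y)+t\sum_{i\in\Omega}\Theta_{yi}\rho(i)>\theta\Big\}.$$
Since $\sum\rho\le Cr/t$, we have $|\mathcal K|\le Cr/(t\theta)$.

Apply Lemma 3.1(b) for the original state, first to the columns of $\Phi$, and then to $G\delta_i$ for $i$ within distance $4R$ of $U_j$. This shows that $\mathcal K\subset U_{j+1}$. It also shows that $\|Fu\|_\Lambda\le2\|Fu\|_\Omega$ for all $u$.

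On $\mathcal K$ we now make three changes:

1. We add to $W$ the remaining Gaussian increments $B(t-\eta)$.
2. We add to $W$ those $\xi_x$ with $|\xi_x|\le t^2$. The other $\xi_x$ are called *large*, and are added to $w$.
3. We set $m=0$, so that these sites are dead.

Call the resulting resolvent $G'$. Let $G^\gamma$ be the resolvent with the additional term $-i\gamma1_{\mathcal K}$, where $\gamma=t\sqrt\theta/r$.

If $Y'$ is the total change of the operator, then $G'_{\Lambda\mathcal Z}=\Phi'A^{1/2}$ with $\Phi'=(1-G'Y')\Phi$. Let $\rho'(y)$ be the squared norm of row $y$ of $\Phi'$.

**Lemma 5.1.** Given $\xi$, w.o.p. $G'$ satisfies (H2) for $j+1$, and
$$\rho'(y)\le C\ell^2r\theta\quad(y\in\Omega\setminus\mathcal K),\qquad\operatorname{Im}G^\gamma_{\mathcal Z\mathcal Z}\ge\frac{c\gamma}{t\ell^2r}A.\tag{5.1}$$

*Proof.* Run the flow of Section 4.1 on $\mathcal K$ until time $t-\eta$. Stop it if some $t\beta_x$ reaches $b_{j+1}/16$, or if some entry has moved by $t^{1/6}$. Note that $b_{j+1}\le t^{0.35}$. Before stopping, Cauchy–Schwarz and then the Ward identity give
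$$t\sum_{y\in\mathcal K}\Theta_{xy}\le(t|\mathcal K|b_{j+1})^{1/2}\le\omega,\qquad t\sum_{y\in\Omega}\Theta_{xy}\le C.\tag{5.2}$$
Hence $\triangle_x\le C\beta_x/t$. By Lemma 4.1, w.o.p. the flow is not stopped.

For a fixed vector $\varphi$, the process $\varphi_s=(1-G(s)Y(s))\varphi$ satisfies $d\varphi_s=-\sum_{i\in\mathcal K}G\delta_i\,\varphi_s(i)\,dB_i$. Stop it also if $\|\varphi_s\|_{\mathcal K}$ doubles. By (5.2), w.o.p. for all $s$,
$$\|\varphi_s-\varphi\|_{\mathcal K}\le\ell\sqrt\omega\,\|\varphi\|_{\mathcal K},\qquad\|\varphi_s-\varphi\|_\Omega\le\ell\|\varphi\|_{\mathcal K}.\tag{5.3}$$
Taking $\varphi=G\delta_x$ shows that $G(s)$ stays $\sqrt\theta$-close to $G$.

Now let $\varphi$ be a column of $\Phi$, and let $y\notin\mathcal K$. Write
$$G_{yi}(s)\varphi_s(i)=G_{yi}(0)\varphi(i)+\big(G_{yi}(s)-G_{yi}(0)\big)\varphi(i)+G_{yi}(s)\big(\varphi_s(i)-\varphi(i)\big).$$
By the definition of $\mathcal K$ and (5.3), the quadratic variation of $\varphi_s(y)$ is at most $C(\theta+t^{1/3}+\ell^2\omega)\le C\theta$. So w.o.p. $|\varphi_s(y)|^2\le C\ell^2\theta$.

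The difference $\varphi_s-\varphi$ is a linear function of the restriction of $\varphi$ to $\mathcal K$. Apply (5.3) to an orthonormal basis of the range of $1_{\mathcal K}F$. Then (5.3) holds simultaneously for all $\varphi=Fu$, with an extra factor $\sqrt r$. In particular $\|\varphi\|_{\mathcal K}\le2\|\varphi_s\|_{\mathcal K}$, and therefore
$$\|\varphi\|_\Omega\le C\ell\sqrt r\,\|\varphi_s\|_\Omega.\tag{5.4}$$

We next bound $G$ in norm at the final time. By (5.2), $t^2\|G_{\mathcal K\mathcal K}\|^2\le t|\mathcal K|\omega\le1$. Let $G^+$ be the resolvent with the additional term $-it1_{\mathcal K}$, so that $\|G^+\|\le C/t$ on $\Omega$. The identities
$$1_{\mathcal K}G=(1-itG_{\mathcal K\mathcal K})1_{\mathcal K}G^+,\qquad G=G^+-itG^+1_{\mathcal K}G$$
show that $\|G\|\le C/t$ on $\Omega$ as well.

The operator at the end of the flow differs from that of $G'$ by a diagonal term of norm $Ct^{7/6}$. It differs from that of $G^\gamma$ by a term of norm at most $2\gamma$. Both are much smaller than $t$. The first correction produces a $Ct^{1/6}$-close resolvent, and changes the entries of a column $\varphi_s$ by at most $C\ell t^{1/6}$. This gives (H2) and the bound on $\rho'$.

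The second correction preserves (5.4). The Ward identity for $G^\gamma$ then gives
$$\langle u,\operatorname{Im}G^\gamma u\rangle\ge\gamma\|G^\gamma u\|_\Omega^2\ge\frac{c\gamma}{\ell^2r}\|Fu\|_\Lambda^2\ge\frac{c\gamma}{t\ell^2r}\langle u,Au\rangle .\qquad∎$$

### 5.2 Avoiding a resonance

Let $G^w$ be obtained from $G'$ by adding $w1_{\mathcal Z}$ to the potential. Here $w$ is the discrepancy at the start of the attempt. On live sites,
$$G^w-G'=-\Phi'\,\mathsf T\,\Phi'^{\,T},\qquad\mathsf T=A^{1/2}\mathcal TA^{1/2},\qquad\mathcal T=(1+wG'_{\mathcal Z\mathcal Z})^{-1}w .$$
Since $w$ is real,
$$\mathcal T^*(\operatorname{Im}G'_{\mathcal Z\mathcal Z})\mathcal T=-\operatorname{Im}\mathcal T.\tag{5.5}$$

**Lemma 5.2.** $\mathbb P(\|\mathsf T\|>\theta^{-3/5})\le C\ell^2\theta^{1/20}$.

*Proof.* If $\mathcal K$ is empty, then (5.5) gives $\|\mathsf T\|\le1$. Otherwise, let $-\sigma$ be the mean of the Gaussian increments on $\mathcal K$. Condition on $\xi$ and on the part of the increments orthogonal to the constants. Then $\sigma$ is Gaussian with standard deviation $((t-\eta)/|\mathcal K|)^{1/2}\ge\gamma$.

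The symmetric matrix $\mathsf T(\sigma)$ extends analytically to the upper half-plane. By (5.5), it has $\operatorname{Im}\mathsf T\le0$ there. At $\sigma+i\gamma$ it is formed with $G^\gamma$. So (5.1) and (5.5) give, w.o.p.,
$$\|\mathsf T(\sigma+i\gamma)\|\le C\ell^2r^2\theta^{-1/2}.$$

We use Kolmogorov's weak-$L^1$ inequality in the following form. Suppose that $f$ is analytic in the upper half-plane and that $\operatorname{Im}f$ has one sign. Then
$$\big|\{\sigma'\in[\sigma-\gamma,\sigma+\gamma]:|f(\sigma')|>u\}\big|\le C\gamma|f(\sigma+i\gamma)|/u .$$
Partition $\mathbb R$ into intervals of length $\gamma$, and sum against the density of $\sigma$. For $u_0>0$ this gives
$$\mathbb P\big(|f(\sigma+i\gamma)|\le u_0,\ |f(\sigma)|>u\big)\le Cu_0/u .$$

Apply this to $f=\langle z,\mathsf Tz\rangle$ for the at most $2r^2$ vectors $z=\delta_x\pm\delta_y$, with $u=c\theta^{-3/5}/r$. By polarization, the probability in the lemma is at most $C\ell^2r^5\theta^{1/10}=C\ell^2\theta^{1/20}$. ∎

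The attempt *succeeds* if the conclusions of Lemma 5.1 hold, no $\xi_x$ on $\mathcal K$ is large, and $\|\mathsf T\|\le\theta^{-3/5}$. In that case we move $w1_{\mathcal Z}$ into $W$ and stop. For $x,y\in\Omega\setminus\mathcal K$, (5.1) gives
$$|G^w_{xy}-G'_{xy}|\le\|\mathsf T\|\sqrt{\rho'(x)\rho'(y)}\le\theta^{1/3}.$$
Put $g=G'_{\mathcal Zx}$. The Ward identity and (5.5) give
$$\sum_{y\text{ live}}tv_y|G^w_{xy}-G'_{xy}|^2=|\operatorname{Im}\langle g,\mathcal Tg\rangle|\le\|\mathsf T\|\rho'(x)\le\theta^{1/3}.$$
Thus $G^w$ is $C\theta^{1/6}$-close to $G'$ on $\Omega\setminus\mathcal K$.

The attempt *breaks down* if a conclusion of Lemma 5.1 fails, or if more than $\ell$ of the $\xi_x$ are large. We then use spare increments for which those conclusions hold, record the difference in $w$, and stop. The sites of $\mathcal K$ remain dead.

In all other cases we add the sites with large $\xi_x$ to $\mathcal Z$, and make the next attempt. The cluster *fails* if no attempt succeeds.

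The expected number of large $\xi_x$ is at most $|\mathcal K|\eta t^{-2}\le t^{0.8}$. So w.o.p. there is no breakdown, and each attempt succeeds with conditional probability at least $1-t^{1/250}$. Hence the cluster fails with probability at most $t^\nu$.

### 5.3 Combining the clusters

Different clusters use disjoint random variables, so they fail independently. We now make all the modifications at once.

For a live $x$ within distance $\ell R/20$ of a small cluster, apply Lemma 3.1(b) and (c), with $U$ the $\ell R/11$-neighbourhood of the cluster in (c). For any other live $x$, apply Lemma 3.1(c) to the ball of radius $2R$ around $x$ and to the original resolvent.

It follows that the new resolvent is $C\theta^{1/6}$-close to the original one on the new live set. Its entries are at most $t^{10d}$ beyond distance $2\ell^2R$, and the islands have diameter at most $2\ell^2R$. Each cell loses at most $Cr/(t\theta)$ live sites. By (2.1), this is a fraction at most $t^{1/3}$.

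Lemmas 3.1(a) and 3.2 now give (G1)–(G3) and (G5), with bubble at most $\theta^{1/2}\le t^a$.

For (G4), first apply Lemma 3.3(b) to the set of newly dead sites. We may take $\varepsilon=\theta$, by Cauchy–Schwarz as in (5.2). Then apply Lemma 3.3(a) to the difference between the new form and $\mathcal E^-$, with $\varepsilon=C\ell\theta^{1/6}$. The total loss is less than $\alpha t^{\kappa/10}$. This proves Proposition 2.4. ∎

## 6 Initialization and iteration of the bootstrap

### 6.1 Proof of Proposition 2.2

Let $t=t_0$. We first work on $\mathbb Z^d$, with $g_\zeta(x)=(H_0-\zeta)^{-1}_{0x}$. The kernel of $e^{-isH_0}$ has modulus $\prod_j|J_{x_j}(2s)|$. We use the Bessel bounds [24]
$$|J_k(u)|\le\min\big\{1,\ C|u^2-k^2|^{-1/4},\ (u/2)^{|k|}/|k|!\big\}.$$
Hölder's inequality for three of the factors bounds the integral of the kernel over $[s,2s]$ by $Cs^{-1/2}$. Times $s\le c|x|$ give an exponentially small contribution. So, uniformly in $\operatorname{Im}\zeta>0$,
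$$|g_\zeta(x)|\le C(1+|x|)^{-1/2}.\tag{6.1}$$

The function $g_\zeta(0)$ extends continuously to the real axis. Its imaginary part there is $\pi$ times the density of $e(k)$, which is positive on $(-2d,2d)$.

For $\operatorname{Im}\zeta\asymp t$, the Combes–Thomas estimate [4] gives $|g_\zeta(x)|\le Ct^{-1}e^{-ct|x|}$. This yields the range $C\ell L$. It also shows that passing to $\mathbb T$ causes errors $O(e^{-\sqrt n})$, which are negligible below. Brouwer's theorem, applied to $m\mapsto(H_0-E-tm)^{-1}_{00}$ on $\mathbb T$, gives a fixed point $m_0$ near $g_{E+i0}(0)$. Put $\zeta=E+tm_0$.

**Condition (G2).** Split the bubble at $|x|=t^{-1/(d+1)}$. By (6.1) and (2.2), it is at most $Ct^{1/(d+1)}\le t^a$.

**Condition (G3).** With $dk$ normalized, the symbol of $\Xi$ at $q$ is
$$\int\frac{dk}{(e(k)-\zeta)(e(k+q)-\zeta)}=\int_0^1du\int\frac{dk}{(2\sum_ja_j\cos k_j-\zeta)^2},$$
where $a_j=|u+(1-u)e^{iq_j}|\ge|2u-1|$. If all $a_j\le|E|/(8d)$, the inner integral is bounded. Otherwise it is at most
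$$\int_0^\infty se^{-cts}\prod_j|J_0(2a_js)|\,ds\le C\int_0^\infty\frac{s^{1/2}e^{-cts}}{1+|2u-1|s}\,ds .$$
Integrating over $u$ gives $t\|\Xi\|\le C\ell\sqrt t$.

**Condition (G4).** The symbol of $1-P$ at $q\in[-\pi,\pi]^d$ is
$$\frac t2\int\Big|\frac1{e(k+q)-\zeta}-\frac1{e(k)-\zeta}\Big|^2dk.\tag{6.2}$$
The functions $(e(\cdot+q)-e)/|q|$ lie in the span of the $\cos k_j$ and $\sin k_j$, and their norms are bounded above and below.

No nonzero element of this span vanishes on the regular part of $\{e=E\}$. Indeed, reflections show that its sine coefficients would vanish. Its cosine coefficients would then define a linear form that vanishes on an open part of the hyperplane $\{\sum_jz_j=E/2\}$. Since $E\ne0$, this form is zero.

By compactness, there is a set of $k$ of measure at least $ct$ on which $|e(k)-E|\le t$ and $|e(k+q)-e(k)|\ge c|q|$. Hence (6.2) is at least $c\min\{1,|q|^2/t^2\}$. The symbol of $\mathcal Y_t$ is at most $C\min\{t,|q|^2/t\}$. This proves (G4). ∎

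### 6.2 Proof of Proposition 2.5

Let $N=10^4d$ and $t_k=t_0^{N^k}$. We pass from $t_k$ to $t_{k+1}$ by boundedly many applications of Proposition 2.3. These bring $b$ down to $t_{k+1}^{2/5}$. We then apply Proposition 2.4. We continue in this way while $t_{k+1}\ge\eta^{1/4}$. After that we use Proposition 2.3 alone, until $t=\eta$.

It takes at most $C\log\ell$ steps to reach a scale $t$, and each step multiplies $R/L$ by at most $\ell^9$. So $R/L\le e^{C(\log\ell)^2}$. The increments of $\delta$ sum to less than $1/10$. Thus (2.4) holds throughout.

All the operators used are almost surely invertible. Indeed, after the first step, each potential that occurs is one of countably many random vectors with a density. Almost surely, no restriction of the corresponding operator to a subset of $\mathbb T$ has eigenvalue $E$.

Let $\mathcal P_k$ be the pending set after the insertion at $t_k$, with $\mathcal P_0=\emptyset$. Put $\varrho_k=t_k^{-3}$, $p=400dN$ and $\nu=N(2p+10d)$. We claim that
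$$\mathbb P(x_1,\dots,x_j\in\mathcal P_k)\le t_k^{pj}\qquad\text{whenever the }x_i\text{ are }\varrho_k\text{-separated.}\tag{6.3}$$

Suppose that $x\in\mathcal P_{k+1}$. Then one of the following occurs within distance $\varrho_{k+1}/4$ of $x$:

1. A cube is replaced between $t_k$ and $t_{k+1}$.
2. A small cluster fails at $t_{k+1}$.
3. The set $\mathcal P_k$ contains $4N$ points that are $\varrho_k$-separated.

To see this, assume that neither 1 nor 3 occurs. Then the pending sites near $x$ are covered by $4N$ balls of radius $\varrho_k$. There are at most $Ct_{k+1}^{-3/10^4}$ of them, and their clusters have diameter at most $C\ell R$. So every cluster within distance $\ell R$ of $x$ is small, and one of these clusters must have failed.

Given the past, each step causes 1 or 2 near $x_i$ with probability at most $t_{k+1}^{2p}$, independently for different $i$. By (6.3) and a union bound, each occurrence of 3 costs a factor at most
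$$(\varrho_{k+1}^dt_k^p)^{4N}\le t_{k+1}^{2p}.$$
Assign a cause to each $x_i$, and condition successively. This bounds the probability at level $k+1$ by $(Ct_{k+1}^{2p})^j$, and proves (6.3) by induction.

For the last $k$ we have $t_k\le\eta^{1/(4N)}$, so $t_k^p\le\eta^{100d}$. Only boundedly many steps remain, and in each of them a given cube is replaced with probability at most $t_k^\nu$. A union bound over $\mathbb T$ completes the proof. ∎

## 7 Proofs of Theorems 1.1 and 1.2 and Corollary 1.3

By the Combes–Thomas estimate, $|\mathsf G_{0x}(E+i\eta)|\le2\eta^{-1}e^{-c\eta|x|}$. Since $n\ge\eta^{-4}$, it suffices to prove the resolvent bounds on $\mathbb T$.

We use Wegner's estimate [4]. It states that the expected number of eigenvalues of $H$ in an interval $I'$ is at most $Cn^d|I'|/\lambda$, and that $\mathbb E\operatorname{Im}\mathsf G_{00}\le C/\lambda$.

Let $G$ be the resolvent of the final state, and write $\mathsf G=\mathsf G(E+i\eta)$. On the event $\mathcal A=\{w\equiv0\}$, (2.5) gives $W=V+\xi1_{\Lambda^c}$.

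### 7.1 The lower bound in Theorem 1.1

Run the construction with $\xi\equiv0$, and work on $\mathcal A$. Let $f_x=\cos(2\pi x_1/L)$, and put
$$\Psi=G(\eta v)^{1/2}:\ell^2(\Lambda)\to\ell^2(\mathbb T),\qquad\mathsf S=(\eta v)^{1/2}\Psi .$$
The Ward identity gives $\|\mathsf S\|\le1$, and hence $\|(H-E)\Psi\|\le C\sqrt\eta$. By (G4), (G5) and (2.3),
$$\|[\mathsf S,f]\|_{\rm HS}^2=2\mathcal E(f)\ge c\eta n^d,\qquad[\mathsf S,f]=\Psi^T[f,H]\Psi.\tag{7.1}$$

For $M\ge1$, let $\Pi$ be the spectral projection of $\Psi^*\Psi$ onto $[0,M^2/\eta]$. Then $\|(H-E-i\eta)\Psi\Pi\|\le CM\sqrt\eta$. Since $\mathsf G[f,H]\mathsf G=[\mathsf G,f]$,
$$\|\Pi^T[\mathsf S,f]\Pi\|_{\rm HS}\le CM^2\eta\,\|[\mathsf G,f]\|_{\rm HS}.$$

Every $\psi$ in the range of $\Psi(1-\Pi)$ satisfies $\|(H-E)\psi\|\le C\eta M^{-1}\|\psi\|$. So the rank of $1-\Pi$ is at most the number of eigenvalues of $H$ within $C\eta/M$ of $E$. Also $\|[\mathsf S,f]\|\le2$. Taking expectations in (7.1) therefore gives
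$$c\eta n^d\le CM^4L^{-2}n^d\,\mathcal D(E,\eta)+C\eta n^d/(\lambda M).$$
Choose $M=C'/\lambda$ with $C'$ large. Since $\eta L^2\ge c\lambda^{-2}$, we obtain $\mathcal D\ge c\lambda^2$. ∎

### 7.2 The upper bound in Theorem 1.1

Now run the construction with Cauchy variables $\xi$. Let $\mathcal H^\circ=H_0+W-E-i\eta1_\Lambda$, with inverse $G^\circ$. Move $m$ to $i$ in boundedly many steps, and apply Lemma 3.1(d) at each step. This shows that $G^\circ$ has range $R^\circ=\ell^CR$.

If a function of $\xi_x$ is bounded and analytic in the lower half-plane, its average equals its value at $-i\eta$. We apply this in two ways to $(H+\xi-E-i\epsilon)^{-1}$, where $\epsilon>0$.

- Given $V$, averaging replaces every $\xi_x$ by $-i\eta$.
- Given everything examined in the construction, averaging replaces only the live $\xi_x$ by $-i\eta$.

By the tower property,
$$(H-E-i\eta-i\epsilon)^{-1}=\mathbb E\big[(H+\xi1_{\Lambda^c}-E-i\eta1_\Lambda-i\epsilon)^{-1}\,\big|\,V\big].\tag{7.2}$$

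Fix $x,y$ with $|x-y|\ge10R^\circ$. Identity (7.2) remains true if we add $-i\eta1_{\{x,y\}}$ to both operators. Their $(x,y)$ entries are then bounded by $1/\eta$, so we may let $\epsilon\downarrow0$. The entry on the left becomes $\mathsf G_{xy}/\det(1-i\eta\mathsf g)$, where $\mathsf g$ is the restriction of $\mathsf G$ to $\{x,y\}$. The determinant has modulus at most $4$.

On $\mathcal A$, the entry on the right is $\varphi(x)$, where $\varphi=(\mathcal H^\circ-i\eta1_{\{x,y\}})^{-1}\delta_y$. Let $\psi=(\mathcal H^\circ-i\eta1_{\{x\}})^{-1}\delta_x$. Both vectors have norm at most $1/\eta$ on $\Lambda$. Let $U$ be the ball of radius $5R^\circ$ around $x$. By (3.1),
$$\varphi(x)=\psi^T[H_0,1_{[U]}]\varphi .$$
Lemma 3.1(b), applied to $\psi$, gives $|\varphi(x)|\le C\eta^{90d-2}$.

Since $\mathbb P(\mathcal A^c)\le\eta^{90d}$, we conclude that $\mathbb E|\mathsf G_{xy}|^2\le\eta^{80d}$. Therefore
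$$\mathcal D(E,\eta)\le100\,\eta(R^\circ)^2\,\mathbb E\operatorname{Im}\mathsf G_{00}+1\le\lambda^{-3}e^{C(\log\ell)^2}.\qquad∎$$

### 7.3 Proof of Theorem 1.2

For live $x$, the resolvent identity and (2.2) give $\|G\delta_x\|_\Lambda\le C\|G^\circ\delta_x\|_\Lambda$. By the Ward identity, $\operatorname{Im}G^\circ_{xx}\ge c$. Fatou's lemma in (7.2) now gives
$$\operatorname{Im}\mathsf G_{xx}\ge c\,\mathbb P(\mathcal A,\ x\in\Lambda\mid V).$$
Averaging over $x$ and using (G5), we obtain $\mathbb E\min\{\operatorname{Im}\mathsf G_{00},1\}\ge c$.

Return to $\mathbb Z^d$ and let $\eta\downarrow0$. For almost every $E\in I$, the event that $\operatorname{Im}\mathsf G_{xx}(E+i0)>0$ for some $x$ has positive probability. It is translation invariant, so it has probability one.

We use a theorem of Jakšić and Last [17]. For independent potentials with densities, the spectral measures of $\delta_x$ and $\delta_y$ are almost surely equivalent, provided their cyclic subspaces are not orthogonal. Here they are not orthogonal, because $\langle\delta_x,H^k\delta_y\rangle>0$ when $k$ is the graph distance from $x$ to $y$. Hence, almost surely, $\operatorname{Im}\mathsf G_{00}(E+i0)>0$ for almost every $E\in I$.

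Consider the set of $E\in I$ at which $1/\mathsf G_{00}-V_0$ does not have a finite non-real boundary value. It is a null set that does not depend on $V_0$. It carries the singular part in $I$ of the spectral measure of $\delta_0$. The average of that measure over $V_0$ is absolutely continuous [4], so almost surely this set has spectral measure zero. The same holds at every site. ∎

### 7.4 Proof of Corollary 1.3

Let $\eta=1/T$. By Plancherel's identity, the quantity to be estimated equals
$$\frac\eta\pi\int\mathbb E\big\||x|\chi(H)\mathsf G(E+i\eta)\delta_0\big\|^2dE .$$
Since $[x_j,H]$ is bounded, we have $\|[x_j,g(H)]\|\le C\int|s\hat g(s)|\,ds$ for every smooth $g$. We use this bound in three ways, with constants that may depend on $\chi$.

- For $E\notin I$, the norm in the integrand is at most $C/(1+|E|)$.
- For $E\in I$, it is at most $C\||x|\mathsf G\delta_0\|+C\|\mathsf G\delta_0\|$, and $\mathbb E\|\mathsf G\delta_0\|^2\le C/(\lambda\eta)$.
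- For $E$ in a compact interval in the interior of $\{\chi=1\}$, it is at least $\||x|\mathsf G\delta_0\|-C$.

Both bounds now follow from Theorem 1.1. ∎
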